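\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\PR}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\bn}{\overline{\nabla}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator*{\esssup}{ess\,sup}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
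\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}

\title{Flux large deviations of Kac's collision process via a two-stage penalization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the full path-space large deviation principle for the empirical measure and collision flux of Kac's particle model of the Boltzmann equation, hard spheres included. The lower bound holds at every path, whether or not it conserves energy. The initial velocities may be deterministic or random, and need only satisfy a large deviation principle at time zero.
\end{abstract}

\section{Introduction}

Kac's process \cite{Ka56} is the basic particle model for the spatially homogeneous Boltzmann equation. Its law of large numbers is well understood, see \cite{Sz84,MM13}. The study of its large deviations goes back to L\'eonard \cite{Le95}, but the known upper and lower bounds agree only on restricted classes of paths. We close this gap.

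The process consists of $N$ velocities in $\bR^d$, $d\ge2$, and has the following features.
\begin{enumerate}[(1)]
\item Particles jump \emph{in pairs}. Given a unit vector $\omega$, the velocities $v,v_*$ become
\begin{equation}\label{eq:rule}
v'=v-((v-v_*)\cdot\omega)\,\omega,\qquad v_*'=v_*+((v-v_*)\cdot\omega)\,\omega .
\end{equation}
\item Collisions \emph{conserve} momentum and energy.
\item The collision rate $N^{-1}B(v-v_*,\omega)$ may be \emph{unbounded and degenerate}. For hard spheres, $B(z,\omega)=|z\cdot\omega|$.
\end{enumerate}
We record the energy per particle $E_N$, the empirical measure $\pi^N_t$, and the empirical flux $Q^N$, which lists all collisions. We show that this triple satisfies the large deviation principle with rate function
\[
I(e,\pi,Q)=I_0(e,\pi_0)+\int S\Big(\frac{\mathrm dQ}{\mathrm dQ^\pi}\,\Big|\,1\Big)\dd Q^\pi,
\qquad Q^\pi=B\,\pi_t(\mathrm dv)\,\pi_t(\mathrm dv_*)\dd\omega\dd t .
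\]
Here $I_0$ is the rate function at time zero and $S(x\,|\,1)=x\log x-x+1$. The formula applies if $Q$ is a flux for $\pi$, the momentum of $\pi_t$ is constant, and its energy never exceeds $e$. Otherwise $I=\infty$.

The obstacle is that energy is not weakly continuous. A vanishing fraction of the particles can store a finite amount of energy and trade it with the others, so paths of finite cost can gain or lose energy \cite{LW02,BBBC23}. A direct change of measure does not reach these paths. Nor can one simply delete their fast collisions, because the slow collisions use particles that the fast ones produce.

\smallskip

Our strategy resembles that of Kraaij \cite{Kr21}, who treats particles that jump one at a time on a finite set. He obtains flux large deviations from a comparison principle for a Hamilton-Jacobi equation, proved by doubling the variables with two penalizations. One is one-sided and detects only a shortage of mass. The other is quadratic. The first is driven to zero with the weight of the second held fixed, and the second is dealt with afterwards. Our two penalizations act on trajectories, in place of viscosity solutions.

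We couple the process to a second particle system, and let $\Psi_2$ be the mean square distance between the two. In the \emph{first stage}, $\Psi_2$ may be of a fixed order $\delta$. We use this freedom to give the second system a target path with speeds at most $R$, for which a one-sided penalization $\Psi_1$ vanishes as $R\to\infty$. The particles that the deleted collisions would have produced come from a reservoir of mass $O(R^{-2})$. In the \emph{second stage} we let $\delta\to0$ and transfer the estimate to the original system.

\smallskip

We now compare with earlier work. L\'eonard \cite{Le95} proved an upper bound for the empirical measure. Fluxes were added in \cite{BBBO21,He23}, in the spirit of \cite{PR19}. For the kernels $1$ and $1+|z|$ and independent initial velocities, Heydecker \cite{He23} proved a lower bound on paths with
\begin{equation}\label{eq:restricted}
\int(|v|^2+|v_*|^2)\dd Q<\infty .
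\end{equation}
He also showed that L\'eonard's rate function cannot give the lower bound in general. Basile, Benedetto, Bertini and Caglioti \cite{BBBC24} found the corrected rate function, which takes the stored energy into account. For hard spheres with microcanonical or canonical initial data they proved the upper bound. They proved the lower bound under \eqref{eq:restricted} and at the energy increasing solutions of Lu and Wennberg \cite{LW02}. The lower bounds for the spatially inhomogeneous models of \cite{Re98,BGSS23} are restricted as well.

To our knowledge the unrestricted lower bound for Kac's process has remained open. Theorem \ref{thm:main} proves it, and shows that the rate function of \cite{BBBC24} is the true one. It also applies to arbitrary deterministic initial data.

Several ingredients are classical. That collisions commute with Gaussian convolution is known from Bobylev's work \cite{Bo88}, and smoothing of paths is also used in the restricted lower bounds above. Coupling two systems through the collision parameter goes back to Tanaka \cite{Ta78}. The appendix uses Grad's compactness argument \cite{Gr63}. The upper bound is not new, and is included because our initial conditions are more general.

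\smallskip

Section \ref{sec:prelim} fixes notation and Section \ref{sec:results} states the results. Section \ref{sec:reduction} reduces the large deviation principle to the two stages. The first is carried out in Section \ref{sec:first}. The second, with the remaining probabilistic estimates, is in Section \ref{sec:second}. Appendix \ref{app} constructs fluxes with a prescribed divergence.

\section{Preliminaries}\label{sec:prelim}

Fix $d\ge2$ and $T>0$. Let $\cP$ be the set of probability measures on $\bR^d$ with the weak topology, and put
\[
\cE(\mu)=\int|v|^2\dd\mu,\qquad \cU(\mu)=\int v\dd\mu,\qquad D_R=\{|v|\le R\}.
\]
We write $\|\cdot\|$ for the total variation norm and $W_2$ for the quadratic Wasserstein distance. Absolutely continuous measures are identified with their densities. For $x,b\ge0$ let $S(x\,|\,b)=x\log(x/b)-x+b$, with $S(0\,|\,b)=b$ and $S(x\,|\,0)=\infty$ for $x>0$. Constants $c,C>0$ may change from line to line.

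\subsection{Large deviations}

All large deviation principles have speed $N$. By \cite[Theorem 4.1.11 and Lemma 1.2.18]{DZ98}, an exponentially tight sequence $Z_N$ in a Polish space satisfies the large deviation principle with good rate function $I$ if, for every $x$,
\begin{equation}\label{eq:local}
\inf_{O}\limsup_N\frac1N\log\PR[Z_N\in O]\le-I(x)\le\inf_{O}\liminf_N\frac1N\log\PR[Z_N\in O].
\end{equation}
Here $O$ runs over the open neighbourhoods of $x$.

We use two standard facts on the relative entropy $\Ent$. First,
\begin{equation}\label{eq:entineq}
\log\PR(O)\ge-\frac{\Ent(\widetilde\PR\,|\,\PR)+\log2}{\widetilde\PR(O)} .
\end{equation}
Second, for marked point processes with bounded intensities $\tilde\ell$ and $\ell$, Girsanov's formula gives $\Ent(\widetilde\PR\,|\,\PR)=\widetilde\bE\int S(\tilde\ell\,|\,\ell)$, where the integral is over times and marks.

\subsection{Collisions, fluxes and paths}

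A \emph{collision} is a point $(v,v_*,\omega)$ of $\cC=\bR^d\times\bR^d\times\mathbb S^{d-1}$. We write
\[
z=v-v_*,\qquad y=z\cdot\omega,\qquad \lambda=\mathrm dv\dd v_*\dd\omega,
\]
where $\mathrm d\omega$ is the uniform probability measure. For fixed $\omega$, the map \eqref{eq:rule} is an orthogonal involution of $\bR^{2d}$. For a finite measure $q$ on $\cC$, define the signed measure $\dv q$ on $\bR^d$ by
\[
\int\varphi\dd(\dv q)=\int\bn\varphi\dd q,\qquad \bn\varphi=\varphi(v')+\varphi(v_*')-\varphi(v)-\varphi(v_*).
\]
Then $\|\dv q\|\le4\|q\|$. The \emph{collision invariants} are the linear combinations of $1$, $|v|^2$ and the coordinates of $v$. If $q$ has compact support, then $\dv q$ annihilates them.

Let $\cM$ be the set of finite measures on $[0,T]\times\cC$ with the weak topology. We work in $\cX=[0,\infty)\times D([0,T];\cP)\times\cM$, with the Skorokhod topology on the second factor.

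\begin{definition}
A \emph{path} is a pair $(\pi,Q)\in C([0,T];\cP)\times\cM$ such that $\pi_t=\pi_0+\dv Q([0,t]\times\cdot)$ for all $t$. The set $\cA\subseteq\cX$ consists of the triples $(e,\pi,Q)$ such that $(\pi,Q)$ is a path and, for all $t$,
\[
\cE(\pi_t)\le e,\qquad\cU(\pi_t)=\cU(\pi_0).
\]
\end{definition}

We put $\Pi^\pi=\pi_t(\mathrm dv)\pi_t(\mathrm dv_*)\dd\omega\dd t$, a measure of mass $T$.

\section{Main results}\label{sec:results}

\subsection{Flux large deviations for Kac's process}

\begin{assumption}\label{ass}
The kernel factorizes as $B(z,\omega)=|z\cdot\omega|^aB_0(z,\omega)$, where $B_0$ is continuous and $c\le B_0(z,\omega)\le C(1+|z|)^b$. The exponents satisfy $a,b\ge0$ and $a+b<2$.
\end{assumption}

In \emph{Kac's process}, each ordered pair $(i,j)\in\{1,\dots,N\}^2$ undergoes the collision $(v_i,v_j,\omega)$ with intensity $N^{-1}B(v_i-v_j,\omega)\dd\omega\dd t$. Let
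\[
\pi^N_t=\frac1N\sum_i\delta_{v_i(t)},\qquad Q^N=\frac1N\sum_{\text{collisions}}\delta_{(t,v_i(t-),v_j(t-),\omega)},\qquad E_N=\cE(\pi^N_0),
\]
and $Z_N=(E_N,\pi^N,Q^N)$. We write $\PR_w$ for the law of the process started from $w\in(\bR^d)^N$. With $Q^\pi=B\,\Pi^\pi$, the \emph{action} is
\[
J(\pi,Q)=\int S\Big(\frac{\mathrm dQ}{\mathrm dQ^\pi}\,\Big|\,1\Big)\dd Q^\pi\quad\text{if }Q\ll Q^\pi,\qquad J(\pi,Q)=\infty\quad\text{otherwise}.
\]

\begin{theorem}\label{thm:main}
Let Assumption \ref{ass} hold. Suppose that $(E_N,\pi^N_0)$ satisfies the large deviation principle on $[0,\infty)\times\cP$ with good rate function $I_0$. Then $Z_N$ satisfies the large deviation principle on $\cX$ with good rate function
\[
I(e,\pi,Q)=\begin{cases}I_0(e,\pi_0)+J(\pi,Q)&\text{if }(e,\pi,Q)\in\cA,\\ \infty&\text{otherwise.}\end{cases}
\]
\end{theorem}

\begin{remark}
The theorem covers every deterministic sequence of initial data with $E_N\to e$ and $\pi^N_0\to\mu$. The measure $\mu$ may be singular, and $e$ may exceed $\cE(\mu)$. Kernels without angular cutoff are not covered, and we make no claim about viscosity solutions of the associated Hamilton-Jacobi equation.
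\end{remark}

\begin{remark}
Collisions with $i=j$ change no velocity, and are allowed only to shorten formulas. They do not occur if $a>0$. Otherwise their number is Poisson with bounded mean, so omitting them does not affect the theorem. The statement for unordered pairs follows by contraction.
\end{remark}

\subsection{Example: hard spheres}

Assumption \ref{ass} holds for hard spheres, and for the kernels $1$ and $1+|z|$. We spell out the two usual choices of random initial data.

\begin{example}[Independent velocities]
Let the initial velocities be independent with density $m=\exp(-V)$, where $V$ is continuous and $V(v)/|v|^2\to\beta\in(0,\infty)$ at infinity. Then
\begin{equation}\label{eq:I0}
I_0(e,\mu)=\Ent(\mu\,|\,m)+\beta(e-\cE(\mu))\quad\text{if }\cE(\mu)\le e,
\end{equation}
and $I_0=\infty$ otherwise. Indeed, exponential tightness and the upper bound follow from Chebyshev's inequality with the functions $\varphi+\beta'|v|^2$, where $\varphi\in C_b(\bR^d)$ and $\beta'<\beta$. For the lower bound, sample from $\mu$ after moving a fraction $(e-\cE(\mu))L^{-2}$ of its mass to a unit ball at distance $L$, and let $L\to\infty$.

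By contraction, $(\pi^N,Q^N)$ satisfies the large deviation principle. On paths of bounded energy and constant momentum, its rate function is
\[
\Ent(\pi_0\,|\,m)+\beta\Big(\sup_{t\le T}\cE(\pi_t)-\cE(\pi_0)\Big)+J(\pi,Q).
\]
\end{example}

\begin{example}[Microcanonical data]
Let the initial velocities be uniform on the sphere $\{\sum v_i=0,\ \sum|v_i|^2=Ne_0\}$. By the microcanonical Sanov theorem of \cite{BBBC24}, the hypothesis of Theorem \ref{thm:main} holds. The function $I_0$ is infinite unless $e=e_0$ and $\cU(\mu)=0$. In that case it is given by \eqref{eq:I0}, with $m$ the centred Maxwellian of energy $e_0$ and $\beta=d/(2e_0)$.
\end{example}

\subsection{The approximation theorem}

Our second result is the outcome of the first stage. It does not involve $B$. Let
\[
K(\pi,Q)=\int F\log F\dd\Pi^\pi\quad\text{if }Q=F\,\Pi^\pi,\qquad K(\pi,Q)=\infty\quad\text{if }Q\not\ll\Pi^\pi .
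\]
A path $(\rho,P)$ is \emph{regular} if $\rho_0$ has compact support and $P=F\,\Pi^\rho$ with $F$ bounded and compactly supported. Regular paths conserve energy.

\begin{theorem}\label{thm:approx}
Let $(e,\pi,Q)\in\cA$ with $K(\pi,Q)<\infty$. Let $R_n\to\infty$, and let $\mu_n\in\cP$ be supported in $D_{R_n}$, with
\begin{equation}\label{eq:mun}
\cE(\mu_n)=e,\qquad\cU(\mu_n)=\cU(\pi_0),\qquad\sup_nR_n^2\|\mu_n-\pi_0\|<\infty .
\end{equation}
Then there are regular paths $(\rho^n,P^n)\to(\pi,Q)$ such that
\[
W_2(\rho^n_0,\mu_n)\to0,\qquad\limsup_nK(\rho^n,P^n)\le K(\pi,Q).
\]
\end{theorem}

\section{Large deviations via doubling of the particle system}\label{sec:reduction}

\subsection{Properties of the action}

Let $\pi^n\to\pi$ with $\pi$ continuous and $\sup_{n,t}\cE(\pi^n_t)<\infty$. The convergence is then uniform in $t$. Since $v$ and $B$ grow less than quadratically,
\begin{equation}\label{eq:cont}
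\cU(\pi^n_t)\to\cU(\pi_t),\qquad Q^{\pi^n}\to Q^\pi\ \text{ in }\cM .
\end{equation}

\begin{lemma}\label{lem:int}
Let $(e,\pi,Q)\in\cA$ with $J(\pi,Q)<\infty$. Then the functions $\log(2+|v|+|v_*|)$, $\log B$, $\log(\mathrm dQ/\mathrm d\Pi^\pi)$ and, if $a>0$, $\log|y|$ belong to $L^1(Q)$. Moreover,
\begin{equation}\label{eq:JK}
J(\pi,Q)=K(\pi,Q)-\int\log B\dd Q-\|Q\|+\|Q^\pi\| .
\end{equation}
\end{lemma}

\begin{proof}
Young's inequality gives $\int\psi\dd Q\le J(\pi,Q)+\int\exp(\psi)\dd Q^\pi$ for $\psi\ge0$. The last integral is finite for $\psi=(2-a-b)\log(2+|v|+|v_*|)$ by the energy bound. It is also finite for $\psi=\log^-B$, since then $B\exp(\psi)\le B\vee1$. With Assumption \ref{ass}, this settles all functions but the third. Finally, $\log(\mathrm dQ/\mathrm dQ^\pi)\in L^1(Q)$ because $x|\log x|\le S(x\,|\,1)+x+1$. Adding $\log B$ gives the remaining claims.
\end{proof}

\subsection{The doubled system}

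Let $F\in C_c([0,T]\times\cC)$ be non-negative. In the \emph{$F$-process}, $N$ velocities $\tilde v_i$ collide with intensities $N^{-1}F(t,\tilde v_i,\tilde v_j,\omega)\dd\omega\dd t$. We call these velocities \emph{labels}, and denote their empirical measure and flux by $\tilde\pi$ and $\tilde Q$. We put $\bar\Pi=\bE\,\Pi^{\tilde\pi}$, so that $\bE\,\tilde Q=F\bar\Pi$.

The four statements below are proved in Section \ref{sec:second}.

\begin{lemma}\label{lem:lln}
\begin{enumerate}[(a)]
\item Let $F$ be as above and $\rho_0\in\cP$. There is a unique path $(\rho,P)$ starting at $\rho_0$ with $P=F\,\Pi^\rho$. For deterministic initial labels with $\tilde\pi_0\to\rho_0$ as $N\to\infty$, we have $(\tilde\pi,\tilde Q)\to(\rho,P)$ in probability and $\bar\Pi\to\Pi^\rho$.
\item Every regular path is a limit of regular paths with the same initial measure and a continuous $F$, along which $K$ converges.
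\end{enumerate}
\end{lemma}

The quadratic penalization of two configurations is
\[
\Psi_2(w,\tilde w)=\frac1N\sum_i|w_i-\tilde w_i|^2 .
\]
The next result is the second stage.

\begin{proposition}\label{prop:double}
Let $x=(e,\pi,Q)\in\cA$ with $J(\pi,Q)<\infty$. Let $N_n\to\infty$ and $w^n,\tilde w^n\in(\bR^d)^{N_n}$, and consider $F_n$-processes started from $\tilde w^n$. Suppose that
\begin{enumerate}[(a)]
\item the energy per particle of $w^n$ tends to $e$, and $\Psi_2(w^n,\tilde w^n)\to0$;
\item $(\tilde\pi^n,\tilde Q^n)\to(\pi,Q)$ in probability, $\bar\Pi_n\to\Pi^\pi$ and $F_n\bar\Pi_n\to Q$;
\item $\limsup_n\int F_n\log F_n\dd\bar\Pi_n\le K(\pi,Q)$.
\end{enumerate}
Then $\liminf_nN_n^{-1}\log\PR_{w^n}[Z_{N_n}\in O]\ge-J(\pi,Q)$ for every neighbourhood $O$ of $x$.
\end{proposition}

We must also bring the initial speeds into a bounded range, and prove the upper bound.

\begin{lemma}\label{lem:fast}
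For $\bar e>0$ there are $C,R_0$ with the following property. Let $R\ge R_0$ and $\tau\in(0,1]$, and start Kac's process from any configuration with $E_N\le\bar e$. With probability at least
\[
\exp\big\{-CN\big(\tau+R^{-2}(1+|\log\tau|)\big)\big\},
\]
at most $CNR^{-2}$ collisions occur in $[0,\tau]$ and all speeds at time $\tau$ are at most $R$.
\end{lemma}

\begin{proposition}\label{prop:upper}
In the setting of Theorem \ref{thm:main}, the sequence $Z_N$ is exponentially tight and the first inequality in \eqref{eq:local} holds.
\end{proposition}

\subsection{The reduction}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:upper}, it remains to prove the second inequality in \eqref{eq:local}. Let $x=(e,\pi,Q)$ with $I(x)<\infty$, let $O$ be a neighbourhood of $x$, and write $J=J(\pi,Q)$. We claim that
\begin{equation}\label{eq:quenched}
\liminf_N\frac1N\log\PR_{v^N}[Z_N\in O]\ge-J
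\end{equation}
for all configurations $v^N$ with $(E_N,\pi^N_0)\to(e,\pi_0)$, where $N$ may run along any subsequence.

The claim suffices. It implies that, for each $\eta>0$, there is a neighbourhood $U$ of $(e,\pi_0)$ such that $\PR_w[Z_N\in O]\ge\exp\{-N(J+\eta)\}$ for all large $N$ and all $w$ whose energy and empirical measure lie in $U$. Integrating over the initial law gives the lower bound.

\smallskip

\emph{Step 1: bounded speeds.} Let $\cS_{N,R}$ be the set of configurations that have all speeds at most $R$ and can be reached from $v^N$ by at most $CNR^{-2}$ collisions. Here $C$ is as in Lemma \ref{lem:fast}, with $\bar e=e+1$.

The curve $\pi$ is continuous and $Q(\{T\}\times\cC)=0$. Hence there is a neighbourhood $O'$ of $x$ with the following property for all small $\tau$ and large $R$. If the event of Lemma \ref{lem:fast} occurs, and the triple of the process restarted at time $\tau$ lies in $O'$, then $Z_N\in O$. Apply the Markov property at time $\tau$, and let $N\to\infty$, $R\to\infty$ and $\tau\to0$ in this order. We see that \eqref{eq:quenched} follows from
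\begin{equation}\label{eq:reduced}
\liminf_{R\to\infty}\ \liminf_N\ \inf_{w\in\cS_{N,R}}\frac1N\log\PR_w[Z_N\in O']\ge-J .
\end{equation}

\emph{Step 2: proof of \eqref{eq:reduced}.} Suppose it fails. Then there are $J'>J$, radii $R_n\to\infty$ and, for each $n$, infinitely many $N$ and $w^{n,N}\in\cS_{N,R_n}$ such that
\begin{equation}\label{eq:contra}
\PR_{w^{n,N}}[Z_N\in O']\le\exp\{-NJ'\}.
\end{equation}
For each $n$, pass to a subsequence in $N$ along which the empirical measure of $w^{n,N}$ converges to some $\mu_n$. This measure is supported in $D_{R_n}$. It satisfies \eqref{eq:mun}, by the conservation laws and the lower semi-continuity of the total variation norm.

By Lemma \ref{lem:int}, $K(\pi,Q)<\infty$. Take $(\rho^n,P^n)$ from Theorem \ref{thm:approx}. By Lemma \ref{lem:lln}(b), we may assume that $P^n=F_n\Pi^{\rho^n}$ with $F_n$ continuous. Choose $N$-point configurations $\tilde w^{n,N}$ whose empirical measures converge to $\rho^n_0$ in $W_2$. Numbering their points optimally, we get
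\[
\lim_N\Psi_2(w^{n,N},\tilde w^{n,N})=W_2(\mu_n,\rho^n_0)^2 .
\]
For fixed $n$, Lemma \ref{lem:lln}(a) applies. Since $F_n$ is continuous, it also gives $F_n\bar\Pi\to P^n$ and $\int F_n\log F_n\dd\bar\Pi\to K(\rho^n,P^n)$. Hence the hypotheses of Proposition \ref{prop:double} hold if $N=N_n$ is chosen large enough. Its conclusion contradicts \eqref{eq:contra}.
\end{proof}

\section{Verification of the approximation theorem}\label{sec:first}

\subsection{A general estimate with a one-sided penalization}

For time-dependent probability densities $f$ and $\rho$, and a radius $R$, let
\[
\Psi_1(f,\rho)=\esssup_{t\le T,\ |v|\le R}\ \log^+\frac{f_t(v)}{\rho_t(v)} .
\]
As in \cite{Kr21}, only a shortage of mass is penalized. This is essential here, because the reservoir may make $\rho/f$ very large.

\begin{lemma}\label{lem:pen}
Let $Q=F_0\Pi^f$ with $K(f,Q)<\infty$. Let $P=F\,\Pi^\rho$, where $F=0$ unless $v,v_*\in D_R$, and $\log F\le L$ for some $L\ge0$. Then
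\[
K(\rho,P)\le K(f,Q)+2\|Q\|\,\Psi_1(f,\rho)+(1+L)\|P-Q\|+\big(T\|P-Q\|\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $p,q$ be the densities of $P,Q$ with respect to $\mathrm dt\dd\lambda$, and $h=p\wedge q$. Since $h\log(p/h)\le p-h$,
\[
p\log F\le h\log\frac{h}{\rho_t(v)\rho_t(v_*)}+(1+L)(p-h).
\]
Where $h>0$ we have $v,v_*\in D_R$. So the first term on the right is at most
\[
h\log F_0+2h\Psi_1\le q\log F_0+(q-h)\log^-F_0+2q\Psi_1 .
\]
As $x\log^2x\le1$ on $[0,1]$, we have $\int(\log^-F_0)^2\dd Q\le T$. The Cauchy-Schwarz inequality then bounds the integral of $(q-h)\log^-F_0$ by $(T\|P-Q\|)^{1/2}$.
\end{proof}

\subsection{The construction of the approximating paths}

We need profiles for the reservoir, and a way to move mass into and out of it.

\begin{lemma}\label{lem:profile}
Let $\Sigma$ be a compact convex subset of
\[
\{(m_0,m_1,m_2)\in\bR\times\bR^d\times\bR\ :\ 0<m_2<m_0,\ |m_1|^2<m_0m_2\}.
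\]
There are functions $k_m$, $m\in\Sigma$, supported in $D_1$, with $\int(1,v,|v|^2)k_m\dd v=m$. On $D_1$ they are smooth in $(m,v)$ and satisfy $c\le k_m\le C$ and $|\nabla_mk_m|\le C$.
\end{lemma}

\begin{proof}
Take $k_m(v)=\exp\{\alpha_0+\alpha_1\cdot v+\alpha_2|v|^2\}$ on $D_1$. For a minimal exponential family with a bounded statistic, the map from natural parameters to means is a smooth diffeomorphism onto the interior of the convex hull of the support of the statistic \cite[Chapter 9]{BN78}. For the statistic $(v,|v|^2)$ on $D_1$, this interior is $\{(u,s):|u|^2<s<1\}$. The parameter $\alpha_0$ adjusts the mass. The bounds follow by compactness.
\end{proof}

\begin{lemma}\label{lem:div}
Let $R\ge1$, and let $\sigma\in L^\infty(\bR^d)$ be supported in $D_R$ and orthogonal to the collision invariants. There is a function $p\ge0$ on $\cC$, vanishing unless $v,v_*\in D_R$, such that
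\[
\dv(p\lambda)=\sigma,\qquad\|p\|_{L^1(\lambda)}\le C\|\sigma\|_1,\qquad\|p\|_\infty\le C\|\sigma\|_\infty .
\]
The constant depends only on $d$, and the map $\sigma\mapsto p$ is continuous in $L^2$.
\end{lemma}

The proof is in Appendix \ref{app}. What matters is that the $L^1$ bound does not depend on $R$.

\begin{proof}[Proof of Theorem \ref{thm:approx}]
Fix $\delta\in(0,T)$. In Steps 2 to 5, constants may depend on $\delta$ but not on $n$.

\smallskip

\emph{Step 1: smoothing.} Since $Q\ll\Pi^\pi$, we can write $Q=Q_t\dd t$. Let
\[
\vartheta(t)=\delta+\int_0^t\max\{1,\delta\|Q_s\|\}\dd s .
\]
Then $\vartheta(t)\to t$ uniformly as $\delta\to0$. Consider the path that rests at $\pi_0$ during $[0,\delta]$, and at time $\vartheta(t)$ has measure $\pi_t$ and flux $Q_t/\vartheta'(t)$. Its flux per unit time is at most $1/\delta$. Since $\vartheta'\ge1$, the time change does not increase $K$. Restricting this path to $[0,T]$ increases $K$ by at most $\vartheta(T)-T$, because $x\log x\ge-1$.

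Let $G$ be the centred Gaussian density on $\bR^d$ with covariance $\delta\,\mathrm{Id}$. Convolve the measures with $G$, and the flux with $G\otimes G$ in $(v,v_*)$. Call the result $(f,q)$. The map \eqref{eq:rule} is linear and preserves $G\otimes G$. Therefore each of the four marginals of the flux, in $v,v_*,v',v_*'$, is convolved with $G$, and $(f,q)$ is again a path. By Jensen's inequality, convolution does not increase $K$. We conclude:
\begin{enumerate}[(i)]
\item as $\delta\to0$, we have $(f,q)\to(\pi,Q)$ and $\limsup K(f,q)\le K(\pi,Q)$;
\item $\cE(f_t)\le e+d\delta$ and $\cU(f_t)=\cU(\pi_0)$, and for $t<\delta$ we have $f_t=\pi_0*G$ and $q_t=0$;
\item the four marginals of $q_t$ have densities bounded uniformly in $t$.
\end{enumerate}

\emph{Step 2: deleting collisions.} Put $R=2R_n$ and $F_0=\mathrm dq/\mathrm d\Pi^f$. We retain the collisions in
\[
\Gamma=\{|v|^2+|v_*|^2\le R^2,\ F_0\le R\}.
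\]
Their four velocities lie in $D_R$. Outside $\Gamma$ we have $\log R\le\log^+F_0+\log(2+|v|+|v_*|)$. The right-hand side is $q$-integrable, by Lemma \ref{lem:int} with $B=1$. Hence
\begin{equation}\label{eq:deleted}
q(\Gamma^c)=o(1/\log R).
\end{equation}
Let $f^n_t=f_t$ for $t\ge\delta$, and
\[
f^n_t=\big((1-t/\delta)\mu_n+(t/\delta)\pi_0\big)*G\qquad\text{for }t\le\delta .
\]
By \eqref{eq:mun}, $f^n$ obeys the energy bound and momentum identity in (ii). Also $K(f^n,q)=K(f,q)$, since $q_t=0$ for $t<\delta$. On $D_R$ we have
\begin{equation}\label{eq:source}
\partial_tf^n_t=\dv(\one_\Gamma q_t)+s_t,
\end{equation}
where $s_t$ is the restriction to $D_R$ of $\dv(\one_{\Gamma^c}q_t)+\one_{\{t<\delta\}}\delta^{-1}(\pi_0-\mu_n)*G$. By (iii), \eqref{eq:mun} and \eqref{eq:deleted},
\begin{equation}\label{eq:sbound}
\|s_t\|_\infty\le C,\qquad\int_0^T\|s_t\|_1\dd t=o(1/\log R).
\end{equation}

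\emph{Step 3: the reservoir.} Put $e'=e+(d+1)\delta$ and $\Lambda=2e'+2e'^2/\delta$. Define $m(t)=(m_0,m_1,m_2)(t)$ by
\[
m_0=\Lambda+R^2\int_{|v|>R}f^n_t,\qquad m_1=R\int_{|v|>R}vf^n_t,\qquad m_2=e'-\int_{D_R}|v|^2f^n_t .
\]
By the energy bound, $m(t)$ lies in
\[
\Sigma=[\Lambda,\Lambda+e']\times\{|m_1|\le e'\}\times[\delta,e'] .
\]
This set does not depend on $n$, and Lemma \ref{lem:profile} applies to it by the choice of $\Lambda$. The reservoir is
\[
r_t(v)=R^{-d-2}k_{m(t)}(v/R).
\]
Its mass, momentum and energy are $R^{-2}m_0$, $R^{-1}m_1$ and $m_2$. Moreover, $r_t\ge cR^{-d-2}$ on $D_R$.

The mass and momentum of $f^n_t$ are constant, and $\dv(\one_\Gamma q_t)$ annihilates the collision invariants. So \eqref{eq:source} gives
\begin{equation}\label{eq:mdot}
\dot m(t)=-\Big(R^2\int s_t,\ R\int vs_t,\ \int|v|^2s_t\Big).
\end{equation}
It follows that $|\dot m|\le CR^2\|s_t\|_1$, and hence $|\partial_tr_t|\le CR^{-d}\|s_t\|_1\one_{D_R}$. By \eqref{eq:mdot}, the function $\sigma_t=s_t+\partial_tr_t$ is orthogonal to the collision invariants. It is supported in $D_R$ and satisfies the bounds \eqref{eq:sbound}. Lemma \ref{lem:div} provides $p_t\ge0$, which can be taken jointly measurable, with
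\begin{equation}\label{eq:pbound}
\dv(p_t\lambda)=\sigma_t,\qquad\|p_t\|_\infty\le C,\qquad\int_0^T\|p_t\|_{L^1(\lambda)}\dd t=o(1/\log R).
\end{equation}

\emph{Step 4: the regular path and its cost.} With $\kappa=(1+\Lambda R^{-2})^{-1}$, set
\[
\rho_t=\kappa\,(\one_{D_R}f^n_t+r_t),\qquad P=\kappa\,(\one_\Gamma q+p\dd t\dd\lambda).
\]
Each $\rho_t$ is a probability density. By \eqref{eq:source} and \eqref{eq:pbound}, $(\rho,P)$ is a path. On $D_R$ we have both $\rho\ge\kappa f^n$ and $\rho\ge\kappa cR^{-d-2}$. Therefore, for large $n$,
\[
\frac{\mathrm dP}{\mathrm d\Pi^\rho}\le\kappa^{-1}\big(R+CR^{2d+4}\big)\le R^{2d+5}.
\]
So $(\rho,P)$ is regular. Furthermore,
\[
\Psi_1(f^n,\rho)\le-\log\kappa\to0,\qquad\|P-q\|=o(1/\log R),\qquad\sup_t\|\rho_t-f_t\|\to0 .
\]
Lemma \ref{lem:pen} with $L=(2d+5)\log R$ now yields $\limsup_nK(\rho,P)\le K(f,q)$.

\smallskip

\emph{Step 5: the initial measure.} The density $f^n_0=\mu_n*G$ has energy $e+d\delta$. Since $\mu_n$ is supported in $D_{R/2}$, the part of this energy outside $D_R$ tends to zero. Hence $r_0$ has energy $\delta+o(1)$.

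The measures $\rho_0$ and $f^n_0$ share the part $\kappa\one_{D_R}f^n_0$. Their remainders have energies $\delta+o(1)$ and $o(1)$. Coupling the remainders independently gives $W_2(\rho_0,f^n_0)^2\le2\delta+o(1)$. Also $W_2(f^n_0,\mu_n)^2\le d\delta$. Thus
\[
\limsup_nW_2(\rho_0,\mu_n)\le(\sqrt2+\sqrt d)\sqrt\delta .
\]
Letting $\delta=\delta_n\to0$ slowly enough and using (i) completes the proof.
\end{proof}

\begin{remark}
The order of the limits matters. The constants in Steps 2 to 4 blow up as $\delta\to0$, so $\Psi_1$ has to be removed first. The estimate also has little room: each replaced collision is charged $O(\log R)$, and \eqref{eq:deleted} is just enough to pay for this.
\end{remark}

\section{The second stage, fast particles and the upper bound}\label{sec:second}

\subsection{Removing the quadratic penalization}

\begin{proof}[Proof of Proposition \ref{prop:double}]
We often omit the index $n$. Quantities formed from the labels carry a tilde, for instance $\tilde y=(\tilde v-\tilde v_*)\cdot\omega$.

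\smallskip

\emph{Step 1: uniform integrability.} For $L>1$ let
\[
\phi_L(x)=x\log x-\one_{\{x>L\}}S(x\,|\,L)=\sup_{\psi\le1+\log L}\big\{x\psi-\exp(\psi-1)\big\}.
\]
The functional $(F\Pi,\Pi)\mapsto\int\phi_L(F)\dd\Pi$ is a supremum of weakly continuous functionals, obtained from bounded continuous $\psi$. So it is lower semi-continuous. Write $Q=F_\infty\Pi^\pi$. By (b) and (c),
\[
\limsup_n\int_{\{F_n>L\}}S(F_n\,|\,L)\dd\bar\Pi_n\le\int_{\{F_\infty>L\}}S(F_\infty\,|\,L)\dd\Pi^\pi .
\]
The right-hand side vanishes as $L\to\infty$. For large $L$ and $x\ge L^2$ we have $4S(x\,|\,L)\ge x\log x$. Therefore
\begin{equation}\label{eq:UI}
\lim_{L\to\infty}\limsup_n\int_{\{F_n>L\}}F_n\log F_n\dd\bar\Pi_n=0 .
\end{equation}

\emph{Step 2: the coupling.} Choose $\theta=\theta_n\in(0,1)$ with $\theta_n\to0$ and $\theta_n\ge\Psi_2(w^n,\tilde w^n)$. If $a>0$, we let $\theta_n\to0$ so slowly that also
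\begin{gather}
|\log\theta_n|\ (F_n\bar\Pi_n)\big(|\tilde y|\le\theta_n^{1/8}\big)\to0,\label{eq:slow1}\\
\limsup_n\int\min\{\log^-|\tilde y|,\,|\log\theta_n|\}\,F_n\dd\bar\Pi_n\le\int\log^-|y|\dd Q .\label{eq:slow2}
\end{gather}
This is possible by a diagonal argument, because $F_n\bar\Pi_n\to Q$ and $\log|y|\in L^1(Q)$.

Start the true velocities $v_i$ from $w^n$. Whenever the labels of $(i,j)$ collide with parameter $\omega$, let $v_i,v_j$ collide with the same $\omega$, unless
\begin{equation}\label{eq:skip}
a>0\quad\text{and}\quad|y|(1+|\tilde y|)\le\theta .
\end{equation}
In that case the true collision is \emph{skipped}. Let $\chi$ be the indicator that it is not skipped.

A joint collision leaves $\Psi_2(v,\tilde v)$ unchanged, since \eqref{eq:rule} is orthogonal. A skipped collision changes $N\Psi_2$ by
\[
-2\tilde y(\tilde y-y)+2\tilde y^2=2y\tilde y\le2\theta .
\]
The expected number of label collisions is $O(N)$ by (b). Hence
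\begin{equation}\label{eq:psi2}
\bE\sup_t\Psi_2(v(t),\tilde v(t))\le C\theta .
\end{equation}

Let $\hat\pi_t$ be the empirical measure of the pairs $(v_i,\tilde v_i)$. Put
\[
\hat\Pi=\bE[\hat\pi_t\otimes\hat\pi_t]\dd\omega\dd t,\qquad\hat Q=F\hat\Pi,
\]
where $F$ is evaluated at the labels. The marginal of $\hat\Pi$ in the labels is $\bar\Pi$. The measure $N\hat Q$ is the expected counting measure of the label collisions.

\smallskip

\emph{Step 3: exceptional collisions.} Let
\[
\Theta_1=\{|v-\tilde v|+|v_*-\tilde v_*|>\theta^{1/4}\},\qquad\Theta_2=\{|\tilde y|\le\theta^{1/8}\},
\]
where we take $\Theta_2=\emptyset$ if $a=0$. By \eqref{eq:psi2}, $\hat\Pi(\Theta_1)\le C\theta^{1/2}$. Put $\zeta=\theta^{-1/8}(1+|\tilde y|)$ and use $F\log\zeta\le F\log^+F+\zeta$. The energy of the labels is bounded by (a). So the Cauchy-Schwarz inequality and \eqref{eq:UI} give
\begin{equation}\label{eq:Theta1}
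\int_{\Theta_1}\log\zeta\dd\hat Q\le\int_{\Theta_1}F\log^+F\dd\hat\Pi+C\theta^{-1/8}\hat\Pi(\Theta_1)^{1/2}\to0 .
\end{equation}
Together with \eqref{eq:slow1}, this shows that $\hat Q(\Theta_1\cup\Theta_2)\to0$. If $a>0$, then
\begin{equation}\label{eq:ycomp}
|y|\ge(1-\theta^{1/8})|\tilde y|\qquad\text{outside }\Theta_1\cup\Theta_2 .
\end{equation}
Thus, for large $n$, all skipped collisions lie in $\Theta_1\cup\Theta_2$.

Apart from $o(N)$ collisions in expectation, each label collision is therefore matched by a true collision at distance at most $\theta^{1/4}$. With (a), (b) and \eqref{eq:psi2}, we conclude that the triple $Z_N$ of the true velocities converges to $x$ in probability. For the same reason, the marginal of $\chi\hat Q$ in $(t,v,v_*,\omega)$ converges to $Q$.

\smallskip

\emph{Step 4: the entropy.} Compare the coupled process with the one in which joint collisions have intensity $N^{-1}B(z,\omega)$, while collisions of labels alone keep the intensity $N^{-1}(1-\chi)F$. In the latter process, the true velocities form Kac's process. Relative entropy decreases under projection. So the law $\widetilde\PR$ of the true system in our coupling satisfies
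\begin{equation}\label{eq:entropy}
\frac1N\Ent(\widetilde\PR\,|\,\PR_{w^n})\le\int S(\chi F\,|\,B)\dd\hat\Pi=\int\chi\,(\log F-\log B-1)\dd\hat Q+\int B\dd\hat\Pi .
\end{equation}
By Step 3 and \eqref{eq:cont}, $\int\chi\dd\hat Q\to\|Q\|$ and $\int B\dd\hat\Pi\to\|Q^\pi\|$. As in Lemma \ref{lem:pen},
\[
\int\chi\log F\dd\hat Q\le\int F\log F\dd\bar\Pi+\big(T\,\hat Q(\chi=0)\big)^{1/2}.
\]
By (c), the upper limit of the right-hand side is at most $K(\pi,Q)$.

It remains to treat $\log B=g-a\log^-|y|$, where $g=a\log^+|y|+\log B_0$. The function $g$ is continuous and bounded below, so $\liminf_n\int\chi g\dd\hat Q\ge\int g\dd Q$. Suppose that $a>0$. Where $\chi=1$, \eqref{eq:skip} gives
\[
\log^-|y|\le|\log\theta|+\log(1+|\tilde y|).
\]
On $\Theta_1$ this is at most $8\log\zeta$, and on $\Theta_2$ it is at most $|\log\theta|+\log2$. By \eqref{eq:Theta1} and \eqref{eq:slow1}, these two sets contribute $o(1)$. Outside them, \eqref{eq:ycomp} gives $\log^-|y|\le\min\{\log^-|\tilde y|,|\log\theta|\}+o(1)$ uniformly. Hence, by \eqref{eq:slow2},
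\[
\limsup_n\int\chi\log^-|y|\dd\hat Q\le\int\log^-|y|\dd Q .
\]
In view of \eqref{eq:JK}, the upper limit of \eqref{eq:entropy} is at most $J(\pi,Q)$. Since $\widetilde\PR[Z_N\in O]\to1$, the result follows from \eqref{eq:entineq}.
\end{proof}

\subsection{The law of large numbers for the labels}

\begin{proof}[Proof of Lemma \ref{lem:lln}]
Let $(\rho,P)$ and $(\rho',P')$ be paths with $\rho_0=\rho'_0$, $P=F\,\Pi^\rho$ and $P'=F'\Pi^{\rho'}$, where $F,F'\le M$. Then $\|\rho_t-\rho'_t\|$ is at most four times the variation of $P-P'$ on $[0,t]$. That variation is at most
\[
2M\int_0^t\|\rho_s-\rho'_s\|\dd s+\int|F-F'|\dd\Pi^\rho .
\]
Gronwall's inequality gives
\begin{equation}\label{eq:gronwall}
\sup_t\|\rho_t-\rho'_t\|+\|P-P'\|\le C_M\int|F-F'|\dd\Pi^\rho .
\end{equation}

(a) The collisions of the $F$-process have total intensity $O(N)$ and take place in a fixed compact set. So $(\tilde\pi,\tilde Q)$ is tight, and its limit points are concentrated on paths. For bounded continuous $\psi$, the variable $\int\psi\dd\tilde Q-\int\psi F\dd\Pi^{\tilde\pi}$ is the terminal value of a martingale with variance $O(1/N)$. Every limit therefore satisfies $P=F\,\Pi^\rho$, which also proves existence. Uniqueness is \eqref{eq:gronwall}, and $\bar\Pi\to\Pi^\rho$ by bounded convergence.

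(b) Choose continuous $F_k\ge0$, uniformly bounded and supported in a common compact set, that converge to $F$ almost everywhere for $\Pi^\rho$. By \eqref{eq:gronwall}, the corresponding paths from (a) converge in total variation. The convergence of $K$ follows because $F_k\log F_k$ is uniformly bounded.
\end{proof}

\subsection{Slowing down the fast particles}

\begin{proof}[Proof of Lemma \ref{lem:fast}]
Call a particle \emph{slow} if $|v|^2\le2\bar e$. Say that it has \emph{level} $\ell\ge0$ if
\[
(5/4)^\ell R<|v|\le(5/4)^{\ell+1}R .
\]
By conservation of energy, at any time at least $N/2$ particles are slow, and at most $n_\ell=N\bar eR^{-2}(4/5)^{2\ell}$ have level $\ell$. The total collision intensity is at most $CN$.

Call a collision \emph{$\ell$-good} if $v$ has level $\ell$, $v_*$ is slow, and $0.4\le y^2/|z|^2\le0.6$. Then $|v'-v_*|$ and $|v_*'-v_*|$ are at most $\sqrt{0.6}\,|z|$. So, for large $R$, both outgoing speeds are at most $\frac45|v|\le(5/4)^\ell R$. Also $|y|\ge1$, whence $B\ge c$. If $j$ particles have level $\ell$, the $\ell$-good collisions thus have intensity at least $cj$, and we may take $c\le1$.

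Let $\tau_\ell=2^{-\ell-1}\tau$. During $(\tau_\ell,2\tau_\ell]$, we require that each particle of level $\ell$ undergoes one $\ell$-good collision, and that nothing else happens. If $j\le n_\ell$ such particles are present at time $\tau_\ell$, this has conditional probability at least
\[
\exp\{-CN\tau_\ell\}\ c^jj!\ \frac{\tau_\ell^j}{j!}\ \ge\ \exp\{-CN\tau_\ell\}\,(c\tau_\ell)^{n_\ell}.
\]
Only finitely many levels can be occupied. The intervals treat them from the top down, so all speeds at time $\tau$ are at most $R$. The number of collisions is at most $\sum_\ell n_\ell\le CNR^{-2}$. Multiplying the probabilities gives the claim, because $\sum_\ell n_\ell|\log(c\tau_\ell)|\le CNR^{-2}(1+|\log\tau|)$.
\end{proof}

\subsection{Exponential tightness and the upper bound}

\begin{proof}[Proof of Proposition \ref{prop:upper}]
Since $I_0$ is good, $E_N$ is exponentially tight, and we may work on $\{E_N\le\bar e\}$. There all $\pi^N_t$ lie in the compact set $\{\cE\le\bar e\}$. The total collision intensity is at most $CN$. The intensity of collisions with $|v|+|v_*|>R$ is at most $CNR^{a+b-2}$.

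A counting process with compensator at most $N\eta$ exceeds $N\varepsilon$ with probability at most $\exp\{-N\varepsilon(\log(\varepsilon/\eta)-1)\}$. We apply this to all collisions, to those with $|v|+|v_*|>R$, and to those in short time intervals. This controls the mass of $Q^N$, its tails, and the modulus of continuity of $\pi^N$, at any prescribed exponential rate. Exponential tightness follows, see \cite[Chapter 4]{FK06}.

Next, every limit as $N\to\infty$ of possible values of $Z_N$ lies in $\cA$. Indeed, the jumps of $\pi^N$ have size at most $4/N$, so the limit curve is continuous. The equation defining a path passes to the limit at time $T$ and at the times not charged by $Q$, and then at all times by right continuity. The constraints follow from \eqref{eq:cont} and the lower semi-continuity of $\cE$. So each $x\notin\cA$ has a neighbourhood that $Z_N$ avoids for large $N$.

Now let $x=(e,\pi,Q)\in\cA$ and $\psi\in C_c([0,T]\times\cC)$. The functional
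\[
J_\psi(\pi,Q)=\int\psi\dd Q-\int(\exp(\psi)-1)\dd Q^\pi
\]
is continuous at $x$. Conditionally on the initial velocities, $\exp\{NJ_\psi(\pi^N,Q^N)\}$ has mean one. Hence the left-hand side of \eqref{eq:local} is at most $-I_0(e,\pi_0)-J_\psi(\pi,Q)$. The variational formula for relative entropy gives $\sup_\psi J_\psi=J$, which completes the proof.
\end{proof}

\appendix

\section{Fluxes with a prescribed divergence}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:div}]
It suffices to treat $R=1$. If $\hat p$ solves the problem for $\sigma(R\,\cdot)$, then $p(v,v_*,\omega)=R^{-d}\hat p(v/R,v_*/R,\omega)$ solves it for $\sigma$, with the same constant.

Let $D=D_1$, and let $\cC_D$ be the set of collisions whose four velocities lie in $D$. For $g\in L^2(D)$ define
\[
\cL g(v)=-\int\one_{\cC_D}\bn g\dd v_*\dd\omega=\nu(v)g(v)-Hg(v),
\]
where $\nu(v)=\int\one_{\cC_D}\dd v_*\dd\omega$. Both $\lambda$ and $\cC_D$ are invariant under exchanging $v$ and $v_*$, and under the involution \eqref{eq:rule}. The function $\bn g$ is even under the first symmetry and odd under the second. Therefore
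\begin{equation}\label{eq:form}
\int_D\varphi\,\cL g\dd v=\frac14\int_{\cC_D}\bn g\,\bn\varphi\dd\lambda=\frac12\int_{\cC_D}(\bn g)^+\,\bn\varphi\dd\lambda .
\end{equation}
We will invert $\cL$ and take $p=\frac12\one_{\cC_D}(\bn g)^+$.

Write $v_*=v+X+Y$, with $X$ parallel and $Y$ orthogonal to $\omega$. Then $v'=v+X$ and $v_*'=v+Y$.

\smallskip

\emph{Step 1: $c\le\nu\le C$.} The upper bound is clear. If $|v|<1/2$, every collision with $|X|,|Y|<1/4$ lies in $\cC_D$. If $|v|\ge1/2$, take $|X|,|Y|<1/2$, both at an angle less than $\pi/3$ from $-v$. Then $2v\cdot X+|X|^2\le0$, and likewise for $Y$. Since $X\perp Y$, the collision lies in $\cC_D$. In each case these $(v_*,\omega)$ form a set of positive measure, and the measure does not depend on $v$.

\smallskip

\emph{Step 2: $H$ is compact.} Integrating out $Y$, the term $g(v')$ has a kernel bounded by $C|X|^{1-d}$. Integrating out $X$, the term $g(v_*')$ has a kernel bounded by $C|Y|^{-1}$. Here we use
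\[
\int\mathrm d\omega\int_{\omega^\perp}\varphi(Y)\dd Y=C\int_{\bR^d}\varphi(Y)|Y|^{-1}\dd Y .
\]
The term $g(v_*)$ has a bounded kernel. So the kernel of $H$ is bounded by $C|v-w|^{1-d}$. Cutting out a neighbourhood of the diagonal shows that $H$ is a norm limit of Hilbert-Schmidt operators on $L^2(D)$. By Young's inequality, $H$ also maps $L^r(D)$ boundedly into $L^{\bar r}(D)$ when $1/\bar r=1/r-1/(2d)\ge0$.

\smallskip

\emph{Step 3: the null space of $\cL$.} By \eqref{eq:form}, $\cL g=0$ if and only if $\bn g=0$ almost everywhere on $\cC_D$. This condition is preserved by translations. So a mollification $g_\varepsilon$ satisfies it everywhere in a slightly smaller ball. Letting $X,Y\to0$ gives $\nabla^2g_\varepsilon(v)[X,Y]=0$ whenever $X\perp Y$. Thus $\nabla^2g_\varepsilon=\alpha(v)\,\mathrm{Id}$ for some function $\alpha$. For $i\ne j$ we get $\partial_j\alpha=\partial_i(\partial_i\partial_jg_\varepsilon)=0$, so $\alpha$ is constant. Hence $g_\varepsilon$ is a collision invariant, and so is $g$. Conversely, all collision invariants lie in the null space.

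\smallskip

\emph{Step 4: the bounds.} By \eqref{eq:form} and Steps 1 to 3, $\cL$ is a self-adjoint Fredholm operator whose null space consists of the collision invariants. Let $\mathrm{pr}$ be the orthogonal projection onto their complement. Then $\mathcal R=\cL^{-1}\mathrm{pr}$ is bounded and self-adjoint on $L^2(D)$, and $\mathrm{pr}$ is bounded on $L^\infty(D)$.

For bounded $\sigma$, the function $g=\mathcal R\sigma$ satisfies $g=\nu^{-1}(\mathrm{pr}\,\sigma+Hg)$. Using Step 2 a total of $d$ times, we obtain
\[
\|g\|_\infty\le C(\|\sigma\|_\infty+\|g\|_2)\le C\|\sigma\|_\infty .
\]
Since $\mathcal R$ is self-adjoint, duality gives $\|g\|_1\le C\|\sigma\|_1$.

Finally, let $\sigma$ be orthogonal to the collision invariants, and put $p=\frac12\one_{\cC_D}(\bn g)^+$. By \eqref{eq:form}, $\dv(p\lambda)=\cL g=\sigma$. The symmetries of $\lambda$ give $\|p\|_{L^r(\lambda)}\le C\|g\|_r$ for $r=1,2,\infty$, and the same estimate holds for differences. This proves the bounds and the continuity.
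\end{proof}

\end{document}
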